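\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Nus}{\mathrm{Nu}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ep}{\varepsilon}

\title{\textbf{The $\Ra^{2/5}$ bound for the heat transport by convection in a domain with slip boundary}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the Nusselt number of Boussinesq convection in a smooth container with the Navier slip condition.
We prove $\Nus\le C\Ra^{2/5}$ in two dimensions, uniformly in the Prandtl number, and $\Nus\le C(\Ra^{2/5}+\Pra^{-1/4}\Ra^{1/2})$ in three dimensions.
For stress-free plates this shows that the exponent $5/12$ of Whitehead and Doering is not sharp.
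For curved walls and walls with friction it excludes the ultimate scaling $\Ra^{1/2}$ in two dimensions.
\end{abstract}

\section{Introduction}

A basic problem in the theory of convection is to determine how much heat a buoyant fluid can carry.
The velocity $u$, the pressure $p$ and the temperature $T$ in an $n$-dimensional domain $\Omega$ solve the Boussinesq system
\begin{equation}\label{B}
\begin{aligned}
\Pra^{-1}(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p&=\Ra\,T\nabla\Phi,\qquad \dv u=0,\\
\partial_tT+u\cdot\nabla T-\Delta T&=0;
\end{aligned}
\end{equation}
here $\Phi$ is the gravitational potential, $\Ra\ge1$ is the Rayleigh number and $\Pra\in(0,\infty]$ is the Prandtl number.
One asks how fast the mean heat flux $\Nus$, called the Nusselt number, can grow with $\Ra$.
The two competing predictions are the classical scaling $\Ra^{1/3}$ \cite{Ma} and the ultimate scaling, which is $\Ra^{1/2}$ up to logarithms \cite{Kr}.
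Between parallel plates one has $\Nus\le C\Ra^{1/2}$ \cite{Ho}, \cite{DC}.
For no-slip plates the exponent can be lowered to $1/3$, at least up to logarithms, if $\Pra$ is infinite or grows with $\Ra$; see e.g.\ \cite{CD}, \cite{OS}, \cite{CNO}.

For stress-free plates, J.~P.~Whitehead and C.~R.~Doering proved
\begin{equation}\label{WD}
\Nus\le C\Ra^{5/12}
\end{equation}
for $n=2$ and all $\Pra$ \cite{WD1}, and for $n=3$ and $\Pra=\infty$ \cite{WD2}.
The latter result was extended to very large finite $\Pra$ in \cite{WW}.
Computations indicate that $5/12$ is the best exponent which their background field method can give \cite{IKP}, \cite{WCKD}, while steady rolls only reach $1/3$ \cite{CC}, \cite{WGLCD}.
To our knowledge \eqref{WD} has not been improved, and it has been an open question whether some flows attain it.

Less is known if the wall has friction or curvature, because the vorticity no longer vanishes there.
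For $n=2$ this case is studied in \cite{DNN}, \cite{BN1}, \cite{BN2}.
The bounds in these papers lie between $\Ra^{5/12}$ and $\Ra^{1/2}$.
For a fixed wall and a fixed finite $\Pra$ they are of order $\Ra^{1/2}$.
This leaves a second question, namely whether the ultimate scaling can occur in two dimensions with partial slip.

The purpose of this paper is to answer both questions in the negative.

Let us fix the setting.
Let $n=2$ or $3$.
Let $\Omega$ be a bounded $C^\infty$ domain in $\mathbf R^n$ or in $\mathbf T^{n-1}\times\mathbf R$, where $\mathbf T^{n-1}$ is a flat torus, and let $\Phi\in C^\infty(\overline\Omega)$.
This includes a layer with wavy walls and a spherical shell with radial gravity.
On $\Gamma=\partial\Omega$ we impose the Navier condition
\begin{equation}\label{N}
u\cdot\nn=0,\qquad \left(2D(u)\nn\right)_{\tan}+\alpha u=0,
\end{equation}
where $\nn$ is the exterior unit normal, $D(u)$ is the symmetric gradient and $0\le\alpha\in C^\infty(\Gamma)$.
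The stress-free case is $\alpha=0$.
We set
\[
\mathcal D(v):=2\int_\Omega|D(v)|^2\,dx+\int_\Gamma\alpha|v|^2\,dS,\qquad
\mathcal R:=\{v\in H^1(\Omega)\mid v\cdot\nn=0,\ \mathcal D(v)=0\}.
\]
We consider solutions such that
\begin{equation}\label{A}
|T|\le1,\qquad u(t)\perp\mathcal R\ \text{ in } L^2(\Omega)\qquad\text{for all } t\ge0.
\end{equation}
The first condition follows from the maximum principle if the initial and boundary temperatures lie in $[-1,1]$.
We need no other information on the thermal boundary condition.
The space $\mathcal R$ consists of rigid motions, and it is trivial unless $\alpha\equiv0$ and $\Omega$ has a continuous symmetry.
In that case the second condition is the usual normalization of the total momentum or angular momentum.

For a function $f$ of time we write
\[
\langle f\rangle:=\limsup_{t\to\infty}\frac1t\int_0^tf(s)\,ds .
\]
We fix a weight $\beta\in C^\infty(\Gamma)$ and define
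\[
\Nus:=\left\langle\int_\Gamma\beta\,\frac{\partial T}{\partial\nn}\,dS\right\rangle,\qquad
E:=1+\left\langle\|u\|_{H^1}^2\right\rangle .
\]
The usual Nusselt number is obtained when $\beta$ is a normalizing constant on the heated component of $\Gamma$ and zero elsewhere.
Our main result reads as follows.

\begin{theorem}\label{M}
There is a constant $C=C(\Omega,\alpha,\Phi,\beta)$ such that, for all $\Ra\ge1$ and $\Pra\in(0,\infty]$, every smooth solution of \eqref{B}, \eqref{N}, \eqref{A} on $\overline\Omega\times[0,\infty)$ satisfies
\[
\max\left(\Nus,\frac E{\Ra}\right)\le
\begin{cases}
C\,\Ra^{2/5}&(n=2),\\
C\left(\Ra^{2/5}+(1+\Pra)^{-1/4}\Ra^{1/2}\right)&(n=3).
\end{cases}
\]
In particular, $\Nus\le C\Ra^{2/5}$ also holds for $n=3$ if $\Pra\ge\Ra^{2/5}$.
\end{theorem}

For the classical configuration the constants do not depend on the aspect ratio, and smoothness is not needed when $n=3$.

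\begin{theorem}[Stress-free plates]\label{F}
Let $\Omega=\mathbf T^{n-1}\times(0,1)$ with arbitrary periods, $\alpha=0$, $\Phi=x_n$ and $\Ra\ge4$.
Let $T=1/2$ on $\{x_n=0\}$, $T=-1/2$ on $\{x_n=1\}$ and $|T|\le1/2$.
Let $\Nus=1+\langle|\Omega|^{-1}\int_\Omega u_nT\,dx\rangle$.
\begin{enumerate}
\item[(i)] If $n=2$, every smooth solution satisfies $\Nus\le(27/4)^{1/5}\,\Ra^{2/5}$.
\item[(ii)] If $n=3$, every Leray--Hopf weak solution satisfies $\Nus\le C(\Ra^{2/5}+\Pra^{-1/4}\Ra^{1/2})$ with an absolute constant $C$.
\end{enumerate}
\end{theorem}

We separate normal and tangential parts as in the work of Y.~Giga and Z.~Gu \cite{GG} on the Helmholtz decomposition of $BMO$ vector fields.
Let $d$ be the distance from $\Gamma$.
They split a field along $\nabla d$ and require boundary control only of the part which is odd under reflection across $\Gamma$.
For this part, a layer potential with bounded density obeys an endpoint estimate which fails for the other part.
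We do not use their theorem, but Lemma \ref{EN} below is analogous to this estimate.
In our problem the odd parts are the normal velocity, which is responsible for the heat flux, and the tangential vorticity.

We take $\delta_0\in(0,1/4]$ so small that $d$ is smooth and $2\delta_0|\Delta d|\le1$ on $\{d\le\delta_0\}$.
We take a smooth vector field $\nu$ on $\overline\Omega$ with $\nu=\nabla d$ on this set.
Let $W_{ij}:=\partial_iu_j-\partial_ju_i$.
Then $W\nu=\nu\times\operatorname{curl}u$ represents the tangential vorticity.
We set
\[
A_\delta(u):=\int_\Omega\frac{|W\nu|}{d+\delta}\,dx+\|u\|_{H^1}.
\]
The two odd parts are linked by an $L^1$ estimate, which is dual to an $L^\infty$ estimate for a potential with bounded density near $\Gamma$.

\begin{lemma}[Estimate of the normal component]\label{EN}
Let $u$ be smooth with $\dv u=0$ in $\Omega$ and $u\cdot\nn=0$ on $\Gamma$.
Then
\[
\int_{\{d<\delta\}}|u\cdot\nabla d|\,dx\le C\delta^2A_\delta(u)\qquad\text{for}\quad 0<\delta\le\delta_0 .
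\]
\end{lemma}

By localizing the temperature equation to $\{d<\delta\}$ as in \cite{CD}, \cite{OS}, we deduce the next lemma.

\begin{lemma}[Estimate of the heat flux]\label{EH}
Under the assumptions of Theorem \ref{M}, we have $E\le C\Ra^2$ and
\[
\max\left(\Nus,\frac E\Ra\right)\le C\left(\frac1\delta+\delta\langle A_\delta(u)\rangle\right)\qquad\text{for}\quad0<\delta\le\delta_0 .
\]
\end{lemma}

The main step is to bound $A_\delta(u)$.

\begin{theorem}[Estimate of the tangential vorticity]\label{EV}
Set $R:=\Ra$ if $n=2$ and $R:=\Ra+E/\Pra$ if $n=3$.
Under the assumptions of Theorem \ref{M},
\[
\langle A_\delta(u)\rangle\le C(RE)^{1/3}+C\,\Ra^{1/4}E^{3/8}\log\frac1\delta\qquad\text{for}\quad0<\delta\le\delta_0 .
\]
\end{theorem}

Let us derive Theorem \ref{M} from these statements.
We set $Q:=E/\Ra$, which is finite.
We set $B:=\Ra^{2/5}$ if $n=2$ and $B:=\Ra^{2/5}+\Pra^{-1/4}\Ra^{1/2}$ if $n=3$, and we take $\delta=\delta_0/B$.
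Then
\[
RE\le B^5Q+B^4Q^2,\qquad \Ra^{1/4}E^{3/8}\le B^{25/16}Q^{3/8},\qquad \log\frac1\delta\le CB^{1/16}.
\]
Lemma \ref{EH} and Theorem \ref{EV} give
\[
\max(\Nus,Q)\le C\left(B+B^{2/3}Q^{1/3}+B^{1/3}Q^{2/3}+B^{5/8}Q^{3/8}\right).
\]
By Young's inequality $Q\le CB$, and hence $\Nus\le CB$.
This proves Theorem \ref{M} unless $n=3$ and $\Pra<1$.
In that case we use $A_\delta(u)\le C\delta^{-1/2}\|u\|_{H^1}$, which is the Schwarz inequality.
With $\delta=\delta_0\Ra^{-1/2}$, Lemma \ref{EH} gives $\max(\Nus,Q)\le C(\Ra^{1/2}+\Ra^{1/4}Q^{1/2})$.
Thus $\max(\Nus,Q)\le C\Ra^{1/2}$, and Theorem \ref{M} follows.

We explain where the gain in Theorem \ref{EV} comes from.
For $n=2$ the proof of \eqref{WD} tests the equation for the vorticity $\omega$ with $\omega$ and uses the $L^2$ norm of $\nabla T$.
We test it with $\omega^3$ and use $|T|\le1$ instead.
If $\omega=0$ on $\Gamma$, this gives $\langle\|\nabla(\omega^2)\|_{L^2}^2\rangle\le C\Ra^2E$, and Hardy's inequality then controls $\int|\omega|/d$.
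If $\omega$ does not vanish on $\Gamma$, we cut it at a time-dependent level $k(t)$ which exceeds its boundary values.
We define $k(t)$ implicitly, in such a way that all time derivatives combine into that of $k^4$.
Neither the pressure nor the Prandtl number then enters the estimate.
For $n=3$ we work with the tangential vorticity only, and we truncate it from above so that vortex stretching is needed only in $L^1$.

Several ingredients are known.
The maximum principle for $T$ is the basis of \cite{CD}, \cite{OS}, \cite{CNO} in the no-slip case.
Uniform-in-time $L^p$ bounds for the vorticity under the Navier condition are found in \cite{LNP}, \cite{DNN}.
The correction of the tangential vorticity by a multiple of $u$ is used in \cite{CMR}, \cite{MR}.
The $L^1$ treatment of vortex stretching goes back to \cite{Co}, and truncation for $L^1$ data to \cite{BG}.

We do not reach the exponent $1/3$, and we do not claim that $2/5$ is optimal.
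The prefactor in Theorem \ref{F} (i) is larger than that of \cite{WD1}, so the improvement is asymptotic.
Unlike \cite{DNN}, \cite{BN1}, \cite{BN2}, we do not track the dependence on $\alpha$ and on the curvature.
For $n=3$ and finite $\Pra$, the smoothness in Theorem \ref{M} is an assumption, which we remove only for flat stress-free plates.

The rest of the paper has three sections.
In Section \ref{S2} we prove Lemmas \ref{EN} and \ref{EH} and prepare an inequality of Hardy type.
In Section \ref{S3} we prove Theorem \ref{EV}.
In Section \ref{S4} we treat flat plates and prove Theorem \ref{F}.

\section{Estimates near the boundary}\label{S2}

We write $\ep:=1/\Pra\in[0,\infty)$ and $\|\cdot\|_q:=\|\cdot\|_{L^q(\Omega)}$, and we sum over repeated indices.
In Sections \ref{S2} and \ref{S3} the positive constants $c$ and $C$ depend only on $\Omega,\alpha,\Phi,\beta$.
The average $\langle\cdot\rangle$ is subadditive and satisfies H\"older's inequality for nonnegative functions.
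The trace inequality on the level sets of $d$ gives
\begin{equation}\label{TR}
\int_{\{d<s\}}|v|\,dx\le Cs\|v\|_{H^1}\quad(s>0),\qquad
\int_\Omega\frac{|v|}{d+\delta}\,dx\le C\|v\|_{H^1}\log\frac1\delta\quad(0<\delta\le\delta_0).
\end{equation}
The second estimate follows from the first by dyadic summation.

\subsection{Estimate for the normal component}

\begin{proof}[Proof of Lemma \ref{EN}]
The function $v:=u\cdot\nu$ vanishes on $\Gamma$.
Since $\dv u=0$, we have $\Delta u_j=\partial_iW_{ij}$.
Hence
\begin{equation}\label{LV}
\Delta v=\dv(W\nu)+r,\qquad r:=(2\partial_iu_j-W_{ij})\partial_i\nu_j+u\cdot\Delta\nu .
\end{equation}
Let $\zeta\in H^1_0(\Omega)$ solve
\[
-\Delta\zeta=\delta^{-2}1_{\{d<\delta\}}\sgn v .
\]
The $C^{1,1}$ function $b:=1-(1-d/\delta)_+^2$ vanishes on $\Gamma$ and satisfies
\[
-\Delta b=\frac2{\delta^2}1_{\{d<\delta\}}-\frac2\delta\left(1-\frac d\delta\right)_+\Delta d\ \ge\ \frac1{\delta^2}1_{\{d<\delta\}} .
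\]
By the comparison principle, $|\zeta|\le b\le\min(1,2d/\delta)$.

We apply the interior gradient estimate in the ball of radius $d(x)/2$ centered at $x$, regarding $\zeta$ as a periodic function if $\Omega\subset\mathbf T^{n-1}\times\mathbf R$.
If $d(x)>2\delta$, then $\zeta$ is harmonic in this ball and $|\nabla\zeta(x)|\le C/d(x)$.
If $d(x)\le2\delta$, then $|\nabla\zeta(x)|\le C(\delta^{-1}+d(x)\delta^{-2})\le C/\delta$.
Thus $|\nabla\zeta|\le C/(d+\delta)$ in $\Omega$.
By \eqref{LV},
\[
\frac1{\delta^2}\int_{\{d<\delta\}}|v|\,dx=\int_\Omega\nabla v\cdot\nabla\zeta\,dx
=\int_\Omega W\nu\cdot\nabla\zeta\,dx-\int_\Omega r\zeta\,dx\le CA_\delta(u).\qedhere
\]
\end{proof}

\subsection{Heat flux and dissipation}

\begin{proof}[Proof of Lemma \ref{EH}]
By \eqref{B} and \eqref{N},
\begin{equation}\label{EI}
\frac\ep2\frac d{dt}\|u\|_2^2+\mathcal D(u)=\Ra\int_\Omega Tu\cdot\nabla\Phi\,dx .
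\end{equation}
Since $u\perp\mathcal R$, Korn's inequality gives $\mathcal D(u)\ge c\|u\|_{H^1}^2$.
Since $|T|\le1$, it follows that
\begin{equation}\label{E2}
\ep\frac d{dt}\|u\|_2^2+c\|u\|_{H^1}^2\le C\Ra^2 .
\end{equation}
In particular, $E\le C\Ra^2$.

For $\psi\in C^\infty(\overline\Omega)$ the temperature equation gives
\begin{equation}\label{TE}
\frac d{dt}\int_\Omega T\psi\,dx=\int_\Omega T(u\cdot\nabla\psi+\Delta\psi)\,dx
+\int_\Gamma\left(\psi\frac{\partial T}{\partial\nn}-T\frac{\partial\psi}{\partial\nn}\right)dS .
\end{equation}
The time average of the left-hand side tends to zero because $T$ is bounded.
Let $\chi$ be smooth with $\chi=1$ near $0$ and $\chi=0$ on $[1,\infty)$.
Let $\varphi$ be either $-\Phi$ or a smooth extension of $\beta$, and take $\psi=\varphi\chi(d/\delta)$.
Then $\|\Delta\psi\|_1\le C/\delta$, and $|\partial\psi/\partial\nn|\le C$ on $\Gamma$.
By Lemma \ref{EN} and \eqref{TR},
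\[
\int_\Omega|u\cdot\nabla\psi|\,dx\le\frac C\delta\int_{\{d<\delta\}}|u\cdot\nabla d|\,dx+C\int_{\{d<\delta\}}|u|\,dx\le C\delta A_\delta(u).
\]
Therefore
\begin{equation}\label{FL}
\left\langle\int_\Gamma\varphi\frac{\partial T}{\partial\nn}\,dS\right\rangle\le C\left(\frac1\delta+\delta\langle A_\delta(u)\rangle\right).
\end{equation}
For $\varphi=\beta$ this is the bound for $\Nus$.
By \eqref{EI} and \eqref{TE} with $\psi=\Phi$,
\[
\frac{\langle\mathcal D(u)\rangle}{\Ra}\le\left\langle\int_\Omega Tu\cdot\nabla\Phi\,dx\right\rangle
\le C+\left\langle-\int_\Gamma\Phi\frac{\partial T}{\partial\nn}\,dS\right\rangle .
\]
The bound for $E/\Ra$ now follows from \eqref{FL} with $\varphi=-\Phi$.
\end{proof}

\subsection{An inequality of Hardy type}

We use Hardy's inequality $\|v/d\|_2\le C\|\nabla v\|_2$ for $v\in H^1_0(\Omega)$ in the following form.

\begin{proposition}\label{H}
Let $g\ge0$ satisfy $g(t)^2\in H^1_0(\Omega)$ for almost every $t$.
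If $\langle\|g\|_2^2\rangle\le X$ and $\langle\|\nabla(g^2)\|_2^2\rangle\le Y$ with $X,Y>0$, then
\[
\left\langle\int_\Omega\frac gd\,dx\right\rangle\le C(XY)^{1/6}.
\]
\end{proposition}

\begin{proof}
We have $|\{d<s\}|\le Cs$ for all $s>0$.
For every $\ell>0$, H\"older's inequality therefore gives
\begin{align*}
\int_\Omega\frac gd\,dx
&\le\left(\int_\Omega\frac{g^4}{d^2}\,dx\right)^{1/4}\left(\int_{\{d<\ell\}}d^{-2/3}\,dx\right)^{3/4}
+\|g\|_2\left(\int_{\{d\ge\ell\}}d^{-2}\,dx\right)^{1/2}\\
&\le C\ell^{1/4}\|\nabla(g^2)\|_2^{1/2}+C\ell^{-1/2}\|g\|_2 .
\end{align*}
The average of the right-hand side is at most $C(\ell Y)^{1/4}+C(X/\ell)^{1/2}$.
We take $\ell=X^{2/3}Y^{-1/3}$.
\end{proof}

\section{Estimates for the tangential vorticity}\label{S3}

In this section we prove Theorem \ref{EV}.
Since $1\le E\le C\Ra^2$, we have
\begin{equation}\label{LO}
1+\langle\|u\|_{H^1}\rangle\le2E^{1/2}\le C\,\Ra^{1/4}E^{3/8}.
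\end{equation}
Thus it suffices to estimate the integral in $A_\delta(u)$.

\subsection{Equation and boundary value}

We set $f:=\Ra\,T\nabla\Phi$, so that $|f|\le C\Ra$, and $L:=\ep(\partial_t+u\cdot\nabla)-\Delta$.
Then
\begin{equation}\label{VE}
Lu=f-\nabla p,\qquad
LW_{ij}=\partial_if_j-\partial_jf_i-\ep\left(\partial_iu_l\,\partial_lu_j-\partial_ju_l\,\partial_lu_i\right).
\end{equation}
Let $\tau$ be a tangent vector at a point of $\Gamma$.
Differentiating $u\cdot\nu=0$ along $\tau$, we get $\tau_i\nu_j\partial_iu_j=-\tau\cdot(\nabla^2d)u$.
Since $\nu=-\nn$ on $\Gamma$, the condition \eqref{N} says that $2\tau\cdot D(u)\nu=\alpha u\cdot\tau$.
Hence
\[
\tau\cdot W\nu=2\tau_i\nu_j\partial_iu_j-2\tau\cdot D(u)\nu=-\tau\cdot(2\nabla^2d+\alpha I)u .
\]
The vectors $W\nu$, $(\nabla^2d)u$ and $u$ are all tangent to $\Gamma$.
Let $M$ be a smooth matrix field on $\overline\Omega$ which equals $2\nabla^2d+\alpha I$ on $\Gamma$.
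We conclude that
\begin{equation}\label{BV}
W\nu+Mu=0,\qquad \nu\cdot Mu=0\qquad\text{on}\quad\Gamma .
\end{equation}

\subsection{A moving level in two dimensions}

Let $n=2$ and $\omega:=W_{12}$.
The quadratic term in \eqref{VE} vanishes, and $|W\nu|=|\omega||\nu|$.
By \eqref{VE} and \eqref{BV},
\begin{equation}\label{V2}
L\omega=\dv F\ \text{ in }\Omega,\qquad |F|\le C\Ra,\qquad |\omega|\le C_0|u|\ \text{ on }\Gamma,
\end{equation}
where $F=(f_2,-f_1)$.

\begin{proposition}\label{ML}
There is a positive function $k=k(t)$ such that $g:=(|\omega|-k)_+$ vanishes on $\Gamma$ and
\[
k\le C\left(1+\|u\|_2+\|g\|_4\right),\qquad\left\langle\|\nabla(g^2)\|_2^2\right\rangle\le C\Ra^2E .
\]
\end{proposition}

\begin{proof}
We recall the estimate $\|u\|_{W^{1,4}}\le C(\|\omega\|_4+\|u\|_2)$ for divergence free fields tangent to $\Gamma$.
The embedding $W^{1,4}(\Omega)\subset C(\overline\Omega)$ is compact.
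Hence for each $\sigma>0$ there is $C_\sigma$ with
\[
\|u\|_\infty\le\sigma\|\omega\|_4+C_\sigma\|u\|_2 .
\]
We fix $\sigma$ so that $C_0\sigma(|\Omega|^{1/4}+1)\le1/2$, and then $\Lambda\ge1$ so that $C_0C_\sigma/\Lambda\le1/2$.
We define $k(t)>0$ by
\begin{equation}\label{K}
\Lambda^{-4}k^4-\int_\Omega(|\omega|-k)_+^4\,dx=1+\|u\|_2^4 .
\end{equation}
The left-hand side is nonpositive at $k=0$ and tends to infinity with $k$.
It is $C^1$ in $(k,t)$, and its $k$-derivative is positive for $k>0$.
Thus $k(t)$ is uniquely determined and is of class $C^1$.
The asserted bound for $k$ is clear from \eqref{K}.

The equation \eqref{K} also gives $\|g\|_4\le k/\Lambda$ and $\|u\|_2\le k/\Lambda$.
Since $|\omega|\le k+g$, we obtain
\[
C_0\|u\|_\infty\le C_0\sigma\left(|\Omega|^{1/4}+1\right)k+C_0C_\sigma k/\Lambda\le k .
\]
By \eqref{V2}, $g=0$ on $\Gamma$.

We differentiate \eqref{K} in time and get
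\begin{equation}\label{DK}
a(t)\frac d{dt}k^4=4\int_\Omega g^3(\sgn\omega)\,\partial_t\omega\,dx+\frac d{dt}\|u\|_2^4,\qquad
a(t):=\Lambda^{-4}+k^{-3}\int_\Omega g^3\,dx .
\end{equation}
Since $\|g\|_4\le k$, we have $\Lambda^{-4}\le a(t)\le1+|\Omega|^{1/4}$.
We test \eqref{V2} with $4g^3\sgn\omega$, which vanishes on $\Gamma$ and has gradient $12g^2\nabla\omega$.
The convective term is $\ep\int_\Omega u\cdot\nabla(g^4)\,dx=0$.
Hence
\[
4\ep\int_\Omega g^3(\sgn\omega)\,\partial_t\omega\,dx=-12\int_\Omega g^2\nabla\omega\cdot(\nabla\omega+F)\,dx
\le-\frac32\|\nabla(g^2)\|_2^2+C\Ra^2\|g\|_2^2 .
\]
By \eqref{E2} we also have $\ep\frac d{dt}\|u\|_2^4\le C\Ra^2\|u\|_2^2$.
We multiply \eqref{DK} by $\ep/a(t)$ and use the two-sided bound for $a$ together with $g\le|\omega|$.
This yields
\[
\ep\frac d{dt}k^4+c\|\nabla(g^2)\|_2^2\le C\Ra^2\|u\|_{H^1}^2 .
\]
Since $k^4\ge0$, averaging in time completes the proof.
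\end{proof}

\begin{proof}[Proof of Theorem \ref{EV} for $n=2$]
Since $|W\nu|\le C(g+k)$, we have
\[
\int_\Omega\frac{|W\nu|}{d+\delta}\,dx\le C\int_\Omega\frac gd\,dx+Ck\log\frac1\delta .
\]
By Proposition \ref{ML}, we may apply Proposition \ref{H} with $X=CE$ and $Y=C\Ra^2E$.
Thus the first term has average at most $C(\Ra\,E)^{1/3}$.
Nash's inequality $\|v\|_2^2\le C\|v\|_1\|\nabla v\|_2$ for $v=g^2\in H^1_0(\Omega)$ gives
\[
\langle\|g\|_4\rangle\le C\left\langle\|g\|_2^{1/2}\|\nabla(g^2)\|_2^{1/4}\right\rangle
\le CE^{1/4}(\Ra^2E)^{1/8}=C\,\Ra^{1/4}E^{3/8}.
\]
Together with Proposition \ref{ML} and \eqref{LO}, this shows $\langle k\rangle\le C\Ra^{1/4}E^{3/8}$.
\end{proof}

\subsection{Estimate for the pressure}

Let $n=3$.
We shall estimate $W\nu+Mu$, whose equation contains $\nabla p$.
The viscous part of the pressure is generated by a density on $\Gamma$.
As in \cite[Section 4]{GG}, we use $\nabla d$ to turn this density into a divergence in $\Omega$.

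\begin{proposition}\label{P}
At each time, $\|\nabla p\|_{3/2}\le C\left(\Ra+\|u\|_{H^1}+\ep\|u\|_{H^1}^2\right)$.
\end{proposition}

\begin{proof}
We set $V:=Mu$ and $Z_{ij}:=\nu_iV_j-\nu_jV_i$.
By \eqref{BV}, on $\Gamma$ we have $\nu_iZ_{ij}=V_j$ and $\nu_iW_{ij}=-(W\nu)_j=V_j$.
Since $W-Z$ is antisymmetric, integration by parts gives
\[
\int_\Omega\partial_i(W_{ij}-Z_{ij})\,\partial_jq\,dx=0\qquad\text{for all}\quad q\in C^\infty(\overline\Omega).
\]
We recall that $\partial_iW_{ij}=\Delta u_j$ and that $\partial_tu$ is orthogonal to gradients.
The momentum equation thus gives
\[
\int_\Omega\nabla p\cdot\nabla q\,dx=\int_\Omega G\cdot\nabla q\,dx,\qquad G_j:=f_j-\ep\,u\cdot\nabla u_j+\partial_iZ_{ij}.
\]
In other words, $\nabla p$ is the gradient part of $G$ in the Helmholtz decomposition.
This projection is bounded in $L^{3/2}(\Omega)$; see \cite{FM}, and \cite{Sc} for a compact manifold with boundary.
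It remains to note that $|\nabla Z|\le C(|u|+|\nabla u|)$ and $\|u\cdot\nabla u\|_{3/2}\le\|u\|_6\|\nabla u\|_2\le C\|u\|_{H^1}^2$.
\end{proof}

\subsection{Truncation in three dimensions}\label{S34}

\begin{proof}[Proof of Theorem \ref{EV} for $n=3$]
Let $\eta$ be any component of $W\nu+Mu$.
It vanishes on $\Gamma$ by \eqref{BV}.
We set $h:=(RE)^{1/3}$.
The contribution of $Mu$ to $A_\delta(u)$ is estimated by \eqref{TR} and \eqref{LO}.
Thus it suffices to prove
\begin{equation}\label{G3}
\left\langle\int_\Omega\frac{|\eta|}d\,dx\right\rangle\le Ch .
\end{equation}

For a smooth function $m=m(x)$ we have
\[
L(mv)=mLv+\ep v\,u\cdot\nabla m-2\dv(v\nabla m)+v\Delta m .
\]
We apply this to the products $\nu_jW_{ij}$ and $M_{ij}u_j$ and use \eqref{VE}.
The terms $m\,\partial_if_j$ are rewritten as $\partial_i(mf_j)-f_j\partial_im$.
With $U:=|u|+|\nabla u|$ we obtain
\[
L\eta=\dv F+S,\qquad |F|\le C(\Ra+U),\qquad |S|\le C\left(\Ra+U+\ep U^2+|\nabla p|\right).
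\]
Since $E\le C\Ra^2$, Proposition \ref{P} gives $\langle\|S\|_1\rangle\le CR$.
For the same reason $h\le CR$.

Let $\theta(s):=\max(-h,\min(s,h))$, $\Psi(s):=\int_0^s\theta^3\ge0$ and $g:=|\theta(\eta)|$.
We test the equation with $\theta(\eta)^3$.
The convective term again integrates to zero, so
\[
\ep\frac d{dt}\int_\Omega\Psi(\eta)\,dx+3\int_\Omega g^2|\nabla\theta(\eta)|^2\,dx
=-3\int_\Omega g^2F\cdot\nabla\theta(\eta)\,dx+\int_\Omega S\,\theta(\eta)^3\,dx .
\]
By Young's inequality,
\begin{equation}\label{T3}
\ep\frac d{dt}\int_\Omega\Psi(\eta)\,dx+\frac38\|\nabla(g^2)\|_2^2\le\frac32\int_\Omega g^2|F|^2\,dx+h^3\|S\|_1 .
\end{equation}
Since $g\le\min(CU,h)$, we have $g^2|F|^2\le C(\Ra^2+h^2)U^2\le CR^2U^2$.
Since $h^3=RE$, averaging \eqref{T3} gives
\[
\left\langle\|\nabla(g^2)\|_2^2\right\rangle\le CR^2E .
\]

We have $|\eta|=g$ where $|\eta|\le h$, and $g=h$ elsewhere.
Hence $|\eta|\le g+h^{-2}|\eta|g^2$.
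By Hardy's inequality,
\[
\int_\Omega\frac{|\eta|}d\,dx\le\int_\Omega\frac gd\,dx+\frac C{h^2}\|\eta\|_2\|\nabla(g^2)\|_2 .
\]
By Proposition \ref{H}, the first term has average at most $C(R^2E^2)^{1/6}=Ch$.
The second term has average at most $Ch^{-2}RE=Ch$.
This proves \eqref{G3}.
\end{proof}

\section{Convection between stress-free plates}\label{S4}

In this section we prove Theorem \ref{F}.
We write $z:=x_n$ and normalize the measure so that $|\Omega|=1$.
All constants are now absolute.

By a Leray--Hopf weak solution we mean a pair $u,T\in L^2_{\mathrm{loc}}([0,\infty);H^1(\Omega))$ with $\ep u\in L^\infty_{\mathrm{loc}}([0,\infty);L^2(\Omega))$ which has the following properties.
The field $u$ is divergence free and tangent to $\Gamma$.
The momentum equation holds against all smooth divergence free fields tangent to $\Gamma$, and the temperature equation holds in the sense of distributions.
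Finally, the energy inequality
\[
\frac\ep2\|u(t)\|_2^2+\int_0^t\|\nabla u\|_2^2\,ds\le\frac\ep2\|u(0)\|_2^2+\Ra\int_0^t\int_\Omega u_nT\,dx\,ds
\]
holds for almost every $t$.
Since $\|u_n\|_2\le\|\nabla u\|_2$, this inequality implies
\begin{equation}\label{FE}
1\le\Nus<\infty,\qquad\langle\|\nabla u\|_2^2\rangle\le E_*:=\Ra\,\Nus .
\end{equation}

For $0<\delta\le1$ we test the temperature equation with $\psi=\min(z/\delta,1)-z$, which vanishes on $\Gamma$.
We get
\[
\frac d{dt}\int_\Omega T\psi\,dx=\frac1\delta\int_{\{z<\delta\}}(u_nT-\partial_zT)\,dx-\int_\Omega u_nT\,dx-1 .
\]
Since $|T|\le1/2$, it follows that
\begin{equation}\label{FN}
\Nus\le\frac1\delta+\frac1{2\delta}\left\langle\int_{\{z<\delta\}}|u_n|\,dx\right\rangle .
\end{equation}

\subsection{An explicit constant in two dimensions}

\begin{proof}[Proof of Theorem \ref{F} (i)]
Here $L\omega=\Ra\,\partial_1T$, $\omega=0$ on $\Gamma$ and $\|\omega\|_2=\|\nabla u\|_2$.
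Testing with $\omega^3/3$, we obtain
\[
\frac\ep{12}\frac d{dt}\|\omega\|_4^4+\|\omega\,\partial_z\omega\|_2^2
=-\|\omega\,\partial_1\omega\|_2^2-\Ra\int_\Omega T\omega^2\partial_1\omega\,dx\le\frac{\Ra^2}{16}\|\omega\|_2^2 .
\]
Hence $\langle\|\partial_z(\omega^2)\|_2^2\rangle\le\Ra^2E_*/4$.

Let $|v|_z$ denote the root mean square of $v$ over the horizontal line at height $z$, and set $J:=\int_0^1|\omega|_y\,dy/y$.
Since $|\omega|_y^2\le y^{1/2}\|\partial_z(\omega^2)\|_2$, for every $\ell>0$ we have
\[
J\le4\ell^{1/4}\|\partial_z(\omega^2)\|_2^{1/2}+\ell^{-1/2}\|\omega\|_2 .
\]
Averaging and then minimizing in $\ell$, we get
\[
\langle J\rangle\le A:=3(2\,\Ra\,E_*)^{1/3}.
\]

We next solve $\Delta u_2=\partial_1\omega$ with $u_2=0$ on $\Gamma$ by a Fourier series in $x_1$.
The zero mode of $u_2$ vanishes.
For a wave number of modulus $\kappa>0$, the kernel which maps $\hat\omega(y)$ to $\hat u_2(z)$ has modulus
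\[
\frac{\sinh(\kappa z_-)\sinh(\kappa(1-z_+))}{\sinh\kappa}\le\sinh(\kappa z_-)\,e^{-\kappa z_+}\le\frac{z_-}{2z_+}\le\frac z{2y},
\]
where $z_-=\min(y,z)$ and $z_+=\max(y,z)$.
The second inequality uses the convexity of $\sinh$ on $[0,\infty)$.
Parseval's identity and Minkowski's inequality give $|u_2|_z\le zJ/2$.
By \eqref{FN},
\[
\Nus\le\frac1\delta+\frac{\delta A}8 .
\]
Since $\Ra\ge4$ and $\Nus\ge1$, we have $A\ge8$, so we may take $\delta=(8/A)^{1/2}$.
Then $\Nus^2\le A/2$, that is, $\Nus^6\le\frac{27}4\Ra^2\,\Nus$.
\end{proof}

\subsection{Reflection of weak solutions}

\begin{proof}[Proof of Theorem \ref{F} (ii)]
Here $d=\min(z,1-z)$.
We use the constant field $e_3$ in place of $\nu$.
Then $r=0$ in \eqref{LV}, and the proof of Lemma \ref{EN} applies to $u\in H^1(\Omega)$.
With \eqref{FN} it gives
\begin{equation}\label{F3}
\Nus\le\frac1\delta+C\delta\sum_{i=1}^2\left\langle\int_\Omega\frac{|W_{i3}|}d\,dx\right\rangle\qquad\text{for}\quad0<\delta\le\frac14 .
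\end{equation}

We extend $u$ and $f=\Ra\,Te_3$ to the torus $\mathbf T^2\times(\mathbf R/2\mathbf Z)$ so that the tangential components are even and the normal components are odd in $z$.
A divergence free test field on the torus is the sum of a field with this parity and a field with the opposite parity.
The first is tangent to $\Gamma$, and the second contributes nothing to the weak formulation.
Thus the extension solves the momentum equation on the torus.

Let $\eta:=W_{i3}$ with $i=1$ or $2$.
It is odd in $z$.
Since $u$ is locally square integrable in time with values in $H^1$, the second equation of \eqref{VE} holds in the sense of distributions, in the form
\[
\ep\left(\partial_t\eta+\dv(u\eta)\right)-\Delta\eta=\dv F+S,\qquad F=f_3e_i,\qquad|S|\le C\ep|\nabla u|^2 .
\]
Let $\rho_j$ be a sequence of standard radial mollifiers in $x$, and let $\eta_j:=\rho_j*\eta$.
This function is still odd and $2$-periodic in $z$, so it vanishes on both plates.
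It solves
\[
L\eta_j=\dv(\rho_j*F)+\rho_j*S+\ep r_j,\qquad r_j:=u\cdot\nabla\eta_j-\rho_j*\dv(u\eta).
\]
On a bounded time interval we have $u\in L^2(H^1)$ and $\eta\in L^2(L^2)$.
The commutator lemma \cite[Lemma II.1]{DL} states that $r_j\to0$ in $L^1(L^1)$ under these conditions.

We fix a time $t_0$ at which $u(t_0)\in H^1(\Omega)$, taking $\ep u$ weakly continuous in time.
We set $R:=\Ra+\ep E_*$ and $h:=(RE_*)^{1/3}$.
We integrate \eqref{T3} for $\eta_j$ over $(t_0,t)$, use $|\rho_j*F|\le\Ra$ and $0\le\Psi(s)\le h^3|s|$, and let $j\to\infty$.
By weak lower semicontinuity, $g:=\min(|\eta|,h)$ satisfies $g^2\in L^2(t_0,t;H^1_0(\Omega))$ and
\[
\int_{t_0}^t\|\nabla(g^2)\|_2^2\,ds\le C\ep h^3\|\eta(t_0)\|_1+C(\Ra^2+\ep h^3)\int_{t_0}^t\|\nabla u\|_2^2\,ds .
\]
Since $\ep h^3\le R^2$, we get $\langle\|\nabla(g^2)\|_2^2\rangle\le CR^2E_*$ from \eqref{FE}.
Here and in \eqref{F3} we start the time averages at $t_0$, which does not change $\Nus$.

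For the layer, the constants in Hardy's inequality and in Proposition \ref{H} do not depend on the periods.
The last paragraph of Section \ref{S34} therefore gives \eqref{G3} with an absolute constant.
By \eqref{F3},
\[
\Nus\le\frac1\delta+C\delta\left(\Ra^2\,\Nus+\ep\,\Ra^2\,\Nus^2\right)^{1/3}.
\]
We take $\delta=1/(4B)$ with $B=\Ra^{2/5}+\ep^{1/4}\Ra^{1/2}$.
Then $\Nus\le C(B+B^{2/3}\Nus^{1/3}+B^{1/3}\Nus^{2/3})$.
Since $\Nus$ is finite, we conclude that $\Nus\le CB$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BN1} F.~Bleitner and C.~Nobili, Bounds on buoyancy driven flows with Navier-slip conditions on rough boundaries, Nonlinearity 37 (2024), 035017.

\bibitem{BN2} F.~Bleitner and C.~Nobili, Scaling laws for Rayleigh--B\'enard convection between Navier-slip boundaries, J. Fluid Mech. 998 (2024), A24.

\bibitem{BG} L.~Boccardo and T.~Gallou\"et, Non-linear elliptic and parabolic equations involving measure data, J. Funct. Anal. 87 (1989), 149--169.

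\bibitem{CC} G.~P.~Chini and S.~M.~Cox, Large Rayleigh number thermal convection: heat flux predictions and strongly nonlinear solutions, Phys. Fluids 21 (2009), 083603.

\bibitem{CNO} A.~Choffrut, C.~Nobili and F.~Otto, Upper bounds on Nusselt number at finite Prandtl number, J. Differential Equations 260 (2016), 3860--3880.

\bibitem{CMR} T.~Clopeau, A.~Mikeli\'c and R.~Robert, On the vanishing viscosity limit for the 2D incompressible Navier--Stokes equations with the friction type boundary conditions, Nonlinearity 11 (1998), 1625--1636.

\bibitem{Co} P.~Constantin, Navier--Stokes equations and area of interfaces, Comm. Math. Phys. 129 (1990), 241--266.

\bibitem{CD} P.~Constantin and C.~R.~Doering, Infinite Prandtl number convection, J. Stat. Phys. 94 (1999), 159--172.

\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989), 511--547.

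\bibitem{DC} C.~R.~Doering and P.~Constantin, Variational bounds on energy dissipation in incompressible flows. III. Convection, Phys. Rev. E 53 (1996), 5957--5981.

\bibitem{DNN} T.~D.~Drivas, H.~Q.~Nguyen and C.~Nobili, Bounds on heat flux for Rayleigh--B\'enard convection between Navier-slip fixed-temperature boundaries, Philos. Trans. Roy. Soc. A 380 (2022), 20210025.

\bibitem{FM} D.~Fujiwara and H.~Morimoto, An $L_r$-theorem of the Helmholtz decomposition of vector fields, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 24 (1977), 685--700.

\bibitem{GG} Y.~Giga and Z.~Gu, The Helmholtz decomposition of a space of vector fields with bounded mean oscillation in a bounded domain, Math. Ann. 386 (2023), 673--712.

\bibitem{Ho} L.~N.~Howard, Heat transport by turbulent convection, J. Fluid Mech. 17 (1963), 405--432.

\bibitem{IKP} G.~R.~Ierley, R.~R.~Kerswell and S.~C.~Plasting, Infinite-Prandtl-number convection. Part 2. A singular limit of upper bound theory, J. Fluid Mech. 560 (2006), 159--227.

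\bibitem{Kr} R.~H.~Kraichnan, Turbulent thermal convection at arbitrary Prandtl number, Phys. Fluids 5 (1962), 1374--1389.

\bibitem{LNP} M.~C.~Lopes Filho, H.~J.~Nussenzveig Lopes and G.~Planas, On the inviscid limit for two-dimensional incompressible flow with Navier friction condition, SIAM J. Math. Anal. 36 (2005), 1130--1141.

\bibitem{Ma} W.~V.~R.~Malkus, The heat transport and spectrum of thermal turbulence, Proc. Roy. Soc. London Ser. A 225 (1954), 196--212.

\bibitem{MR} N.~Masmoudi and F.~Rousset, Uniform regularity for the Navier--Stokes equation with Navier boundary condition, Arch. Ration. Mech. Anal. 203 (2012), 529--575.

\bibitem{OS} F.~Otto and C.~Seis, Rayleigh--B\'enard convection: improved bounds on the Nusselt number, J. Math. Phys. 52 (2011), 083702.

\bibitem{Sc} G.~Schwarz, Hodge Decomposition: A Method for Solving Boundary Value Problems, Lecture Notes in Math. 1607, Springer, 1995.

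\bibitem{WW} X.~Wang and J.~P.~Whitehead, A bound on the vertical transport of heat in the `ultimate' state of slippery convection at large Prandtl numbers, J. Fluid Mech. 729 (2013), 103--122.

\bibitem{WCKD} B.~Wen, G.~P.~Chini, R.~R.~Kerswell and C.~R.~Doering, Time-stepping approach for solving upper-bound problems: application to two-dimensional Rayleigh--B\'enard convection, Phys. Rev. E 92 (2015), 043012.

\bibitem{WGLCD} B.~Wen, D.~Goluskin, M.~LeDuc, G.~P.~Chini and C.~R.~Doering, Steady Rayleigh--B\'enard convection between stress-free boundaries, J. Fluid Mech. 905 (2020), R4.

\bibitem{WD1} J.~P.~Whitehead and C.~R.~Doering, Ultimate state of two-dimensional Rayleigh--B\'enard convection between free-slip fixed-temperature boundaries, Phys. Rev. Lett. 106 (2011), 244501.

\bibitem{WD2} J.~P.~Whitehead and C.~R.~Doering, Rigid bounds on heat transport by a fluid between slippery boundaries, J. Fluid Mech. 707 (2012), 241--259.

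\end{thebibliography}

\end{document}
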